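\documentclass[a4paper]{amsart}

\usepackage[OT2,T1]{fontenc}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{question}[subsection]{Question}

\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{example}[subsection]{Example}
\newtheorem{construction}[subsection]{Construction}

\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\newcommand{\op}{\operatorname}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\SK}{\operatorname{SK}_1}
\newcommand{\K}{\operatorname{K}}
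\newcommand{\Kbar}{\overline{\operatorname{K}}_2}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\gr}{\operatorname{gr}}

\begin{document}

\title[The local-global principle for reduced Whitehead groups]{$\K_2$ of division algebras and the local-global principle for reduced Whitehead groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the reduced Whitehead group $\SK$ does not satisfy the local-global principle over semi-global fields. For every prime power $n\geq 3$, we construct a division algebra of degree $n^3$ over such a field and an element of reduced norm one which is a product of commutators over the completion at every discrete valuation, but not over the field itself. The local-global principle therefore fails for the Kneser--Tits problem and for $R$-equivalence on simply connected groups. The obstruction lies one degree higher in K-theory: for a constant algebra $A$ and a curve degenerating to a rational curve with $r$ split nodes, the group of locally trivial classes surjects onto $r$ copies of the quotient of $\K_2(A)$ by the transfers from commutative fields.
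\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Reduced Whitehead groups over semi-global fields}
A \emph{semi-global field} is the function field $F$ of a curve over a complete discretely valued field. The patching method of Harbater, Hartmann and Krashen \cite{hhk:patching} has shown that a good part of the arithmetic of such a field is controlled by its completions $F_v$, where $v$ runs through the set $\Omega_F$ of all discrete rank one valuations. Under suitable assumptions on the residue characteristic, there are local-global principles for isotropy of quadratic forms of dimension at least three \cite{ctps:patching}, for rational points on twisted flag varieties \cite{gille:parimala}, and for the groups ${\rm H}^d(F,\Z/m(d-1))$ with $d\geq 2$ \cite{hhk:cohomology}.

For a central simple $F$-algebra $A$, the reduced norm $\Nrd\colon \K_1(A)\to F^\times$ gives rise to two such problems. Its cokernel classifies torsors under ${\rm SL}_1(A)$, and the corresponding local-global principle is the subject of \cite{pps,cthhkps:constant,suresh}. Its kernel is the \emph{reduced Whitehead group} $\SK(A)$, which measures how far the elements of reduced norm one are from being products of commutators. We will be concerned with the kernel, and write
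\[
\Sha(F,A):=\ker\Big(\SK(A)\to\prod_{v\in\Omega_F}\SK(A\otimes_FF_v)\Big).
\]

\begin{question}\label{q:main}
Is $\Sha(F,A)$ trivial for every central simple algebra $A$ over a semi-global field $F$?
\end{question}

Our first result says that the answer is negative, even in residue characteristic zero and for algebras defined over the residue field.

\begin{theorem}[Theorem~\ref{thm:main-body}]\label{thm:main}
Let $n\geq 3$ be a prime power and put $n'=n/\gcd(2,n)$. There are a field $k$ of characteristic zero and a central division $k$-algebra $A$ of degree $n^3$ with the following property. For $r\geq 1$, let $F$ be the function field of the curve
\begin{equation}\label{eq:curve}
y^2=x\prod_{i=1}^r(x-i^2)^2+q
\end{equation}
over $k((q))$. Then $\Sha(F,A\otimes_kF)$ surjects onto $(\Z/n')^r$.
\end{theorem}

The algebras which appear here are of a classical kind.

\begin{example}[Platonov]\label{ex:platonov}
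The first algebras with $\SK(A)\neq 0$ were found by Platonov \cite{platonov}. They are tensor products of two cyclic algebras over a field $k_0((x_1))((x_2))$, with residue algebra a bicyclic extension $L/k_0$. Passing to leading coefficients relates $\SK(A)$ to the Tate cohomology group $\widehat{\rm H}{}^{-1}(\Gamma,L^\times)$, where $\Gamma=\op{Gal}(L/k_0)$. If $k_0$ is a local field, this group is ${\rm H}_2(\Gamma,\Z)$.

We use three cyclic algebras instead of two. The relevant group is then $\widehat{\rm H}{}^{-2}(\Gamma,L^\times)\cong{\rm H}_3(\Gamma,\Z)$, and the locally trivial classes of Theorem~\ref{thm:main} come from the part of it which is not induced from bicyclic subgroups.
\end{example}

\subsection{An obstruction in $\K_2$}
Theorem~\ref{thm:main} is deduced from a statement about arbitrary central simple $k$-algebras $A$. If $k'/k$ is a finite extension, a finitely generated $A\otimes_kk'$-module defines a transfer map $\K_2(k')\to\K_2(A)$. Let $\Kbar(A)$ be the quotient of $\K_2(A)$ by the images of all these maps.

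\begin{theorem}[Theorem~\ref{thm:surjective}]\label{thm:k2}
Let $A$ be a central simple algebra over a field $k$ of characteristic zero. Let $\cX$ be a regular flat projective curve over $k[[q]]$ with function field $F$, whose special fiber is obtained from $\mathbb{P}^1_k$ by gluing $r$ disjoint pairs of rational points to nodes. Then there is a surjective homomorphism
\[
\rho\colon\Sha(F,A\otimes_kF)\to\Kbar(A)^r.
\]
\end{theorem}

Some comments on earlier work, on the proofs and on the scope of these results are in order.

\begin{remark}\label{rem:survey}
The results closest to Question~\ref{q:main} that we know of are the following.
\begin{enumerate}
\item In several cases $\SK(A)$ itself vanishes. This holds for squarefree index by Wang's theorem \cite{wang}. Bhaskhar \cite{bhaskhar} used patching to prove it for algebras of prime exponent $\ell\neq p$ over function fields of $p$-adic curves containing the $\ell^2$-th roots of unity.
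\item For biquaternion algebras in residue characteristic zero, a theorem of Rost and the main result of \cite{hhk:cohomology} combine to give a positive answer, cf. Proposition~\ref{prop:biquaternion}.
\item Loops in the reduction graph are known to obstruct the local-global principle for \emph{torsors}. This was discovered for tori by Colliot-Th\'el\`ene, Parimala and Suresh \cite{ctps:reciprocity}. Together with Harbater, Hartmann and Krashen, they described the obstruction for tori and for constant reductive groups $G$ in terms of $R$-equivalence on $G$ over the residue fields \cite{cthhkps:tori,cthhkps:constant}. For $G={\rm SL}_1(A)$, this means that $\SK(A)$ obstructs the principle for reduced norms. Theorem~\ref{thm:k2} is an analogue one degree higher.
\item For a torus $T$, one has $T(F)/R\cong{\rm H}^1(F,S)$ with $S$ a flasque torus \cite{ct:sansuc}, so the local-global principle for $R$-equivalence is a special case of the one for torsors. We know of no such reduction for ${\rm SL}_1(A)$.
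\end{enumerate}
\end{remark}

\begin{remark}\label{rem:methods}
The map $\rho$ is modelled on the connecting map in Milnor's Mayer--Vietoris sequence \cite{milnor}. It is well defined because of the Gersten conjecture for Azumaya algebras \cite{ct:ojanguren,panin:suslin}. For surjectivity, we view a relation in the Steinberg group as a nodal curve in a compactification of ${\rm SL}_m(A)$, and deform this curve by the methods used for rationally connected varieties \cite{kollar}. The computation of transfers uses associated graded modules as in \cite{tignol:wadsworth}. The idea of detecting a class by a cohomology class which vanishes on all bicyclic subgroups is taken from Bogomolov's work on unramified Brauer groups \cite{bogomolov}.
\end{remark}

\begin{remark}\label{rem:scope}
We do not prove that $\rho$ is injective. We also do not determine the smallest degree in which the principle fails: our smallest example has degree $27$. The fields in Theorem~\ref{thm:main} have cohomological dimension $7$, so they have no bearing on Suslin's conjecture that $\SK$ vanishes in cohomological dimension at most $3$.
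\end{remark}

\subsection{The Kneser--Tits problem and $R$-equivalence}
Let $G$ be a simply connected, absolutely almost simple, isotropic group over $F$, and let $G(F)^+$ be the subgroup generated by the rational points of the unipotent radicals of parabolic subgroups. The Kneser--Tits problem asks for a description of $G(F)/G(F)^+$, see \cite{gille:bourbaki} for a survey and \cite{cesnavicius} for its recent solution in cohomological dimension at most $2$. Theorem~\ref{thm:main} shows that over semi-global fields the problem cannot be reduced to the completions.

\begin{corollary}[Corollary~\ref{cor:kt-body}]\label{cor:kt}
There are a semi-global field $F$ and simply connected, absolutely almost simple $F$-groups $G$ and $H$, with $G$ isotropic and $H$ anisotropic, such that neither of the maps
\[
G(F)/G(F)^+\to\prod_{v\in\Omega_F}G(F_v)/G(F_v)^+,\qquad H(F)/R\to\prod_{v\in\Omega_F}H(F_v)/R
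\]
is injective.
\end{corollary}

\emph{Structure of the paper:} Section~\ref{sec:prelims} collects what we need from K-theory. In Section~\ref{sec:invariant} we give a criterion for local triviality and construct $\rho$, whose surjectivity is the subject of Section~\ref{sec:lifting}. Section~\ref{sec:laurent} exhibits algebras with $\Kbar(A)\neq 0$. The counterexamples and some consequences for algebras of small degree are in Section~\ref{sec:applications}.

\section{Preliminaries and notation}
\label{sec:prelims}

Throughout, $k$ is a field of characteristic zero and $A$ is a central simple $k$-algebra. For a commutative $k$-algebra $R$ we write $A_R=A\otimes_kR$. Modules are left modules, and K-groups are written additively. Recall that $\K_1={\rm GL}/{\rm E}$, and that $\K_2$ is the kernel of the surjection ${\rm St}\to{\rm E}$ and is central in the stable Steinberg group ${\rm St}$ \cite{milnor}. The group $\SK$ of a central simple algebra is killed by the degree of the algebra.

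If $R$ is regular noetherian, then so is $A_R$, and its K-theory is that of the category of finitely generated modules. We use Quillen's localization, d\'evissage and homotopy invariance theorems in this setting \cite{quillen}. In particular, the boundary maps in localization sequences commute with exact functors which preserve the Serre subcategories in question.

\begin{definition}\label{def:k2bar}
Let $k'/k$ be a finite field extension and let $M$ be a finitely generated $A_{k'}$-module. The functor $M\otimes_{k'}-$ induces a homomorphism $M_*\colon\K_2(k')\to\K_2(A)$. We denote by $\K_2(A)_{\rm dec}$ the subgroup generated by the images of all the $M_*$, and we put $\Kbar(A)=\K_2(A)/\K_2(A)_{\rm dec}$.
\end{definition}

\begin{definition}\label{def:model}
A \emph{split nodal model of genus $r$} is a regular flat projective curve $\cX$ over $k[[q]]$ whose scheme-theoretic special fiber $X$ is obtained from $\mathbb{P}^1_k$ by gluing $r$ disjoint pairs $(a_i,b_i)$ of rational points to nodes $P_i$.
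\end{definition}

For such a model, we choose a coordinate $u$ on $\mathbb{P}^1_k$ for which all $a_i,b_i$ lie in $\mathbb{A}^1_k$, so that $\infty$ is a smooth rational point of $X$. We write $\eta$ for the generic point of $X$, with residue field $k(u)$, and $F$ for the function field of $\cX$.

\subsection{Local rings}
The main external input is the injectivity part of the Gersten conjecture.

\begin{theorem}[\cite{ct:ojanguren,panin:suslin}]\label{thm:gersten}
Let $R$ be a regular local $k$-algebra with fraction field $E$. Then $\K_1(A_R)\to\K_1(A_E)$ is injective.
\end{theorem}

\begin{proof}
The cited papers treat local rings of smooth $k$-schemes. In general, by Popescu's theorem \cite{popescu}, $R$ is a filtered colimit of such local rings $R_j$. A class which dies over $E$ dies over $R[1/f]$ for some $f\neq0$. For large $j$ it therefore comes from a class over $R_j$ which dies over $R_j[1/f_j]$, with $f_j\neq 0$, and that class is zero.
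\end{proof}

Purity will only be needed at rational points of surfaces, where it has a direct proof.

\begin{lemma}\label{lem:purity}
Let $R$ be a regular local $k$-algebra of dimension $2$ with residue field $k$ and fraction field $E$. Then $\SK(A_E)$ is contained in the image of $\K_1(A_R)$.
\end{lemma}

\begin{proof}
Let $\mathcal{M}$ be the category of finitely generated $A_R$-modules which are torsion over $R$. We have exact sequences
\[
\K_1(A_R)\to\K_1(A_E)\xrightarrow{\partial}\K_0(\mathcal{M}),\qquad
\K_0(A)\to\K_0(\mathcal{M})\to\bigoplus_{\op{ht}\mathfrak{p}=1}\K_0(A_{\kappa(\mathfrak{p})}).
\]
If $V$ is a finitely generated $A$-module and $t_1,t_2$ are regular parameters of $R$, then $V$ is the cokernel of the injective endomorphism $t_2$ of $V\otimes_kR/t_1$. Hence $\K_0(A)\to\K_0(\mathcal{M})$ is zero. Now let $g\in{\rm GL}_m(A_E)$ have reduced norm one. The component of $\partial[g]$ in $\K_0(A_{\kappa(\mathfrak{p})})\cong\Z$ is determined by its length over $R_{\mathfrak{p}}$. Up to sign, this length is the valuation of the determinant of $g$ as an $E$-linear map. That determinant is a power of $\Nrd(g)=1$, so $\partial[g]=0$.
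\end{proof}

\begin{lemma}\label{lem:hensel}
Let $R$ be a complete noetherian local domain containing $k$, with fraction field $E$ and residue field $\kappa$. If $\xi\in\K_1(A_R)$ has reduced norm one and vanishes in $\K_1(A_\kappa)$, then it vanishes in $\K_1(A_E)$.
\end{lemma}

\begin{proof}
Elementary matrices lift from $A_\kappa$ to $A_R$, so $\xi$ is represented by a matrix $g$ congruent to $1$ modulo the maximal ideal. Let $d=\deg A$. The binomial series gives a matrix $h\equiv 1$ with $h^d=g$. Then $\Nrd(h)$ is a root of unity congruent to $1$, hence equal to $1$. Over $E$ we obtain $\xi=d[h]$ with $[h]\in\SK(A_E)$, and this is zero.
\end{proof}

\subsection{The affine line}
The next lemma explains the role of $\K_2(A)_{\rm dec}$.

\begin{lemma}\label{lem:line}
Let $S$ be the semilocal ring of $\mathbb{A}^1_k=\Spec k[u]$ at a finite set $\Sigma$ of closed points.
\begin{enumerate}
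\item The map $\K_1(A_S)\to\K_1(A_{k(u)})$ is injective.
\item If $a,b\in\Sigma$ are rational points and $\beta\in\K_2(A_S)$, then $\beta(b)-\beta(a)\in\K_2(A)_{\rm dec}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P$ be a closed point of $\mathbb{A}^1_k$ with minimal polynomial $m_P$, let $u_P\in k(P)$ be the image of $u$, and let $\gamma\in\K_1(A_{k(P)})$. By Morita equivalence, $\gamma$ is the class of an automorphism $c$ of the simple $A_{k(P)}$-module $M$. Inside the division algebra of endomorphisms of $M$, the element $c$ generates a finite field extension $k'$ of $k(P)$, and $M$ is an $A_{k'}$-module. Applying the functor $M\otimes_{k'}-$ to the symbol $\{u-u_P,c\}\in\K_2(k'[u,1/m_P])$ gives a class
\[
\beta_\gamma\in\K_2(A_{k[u,1/m_P]}).
\]
Its boundary at $P$ is $\pm\gamma$, and its value at a rational point $a\neq P$ is $M_*\{a-u_P,c\}\in\K_2(A)_{\rm dec}$.

It follows that the first map in the exact sequence
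\[
\K_2(A_{k(u)})\to\bigoplus_{P\in\Sigma}\K_1(A_{k(P)})\to\K_1(A_S)\to\K_1(A_{k(u)})
\]
is surjective, which proves (1). For (2), the exact sequence
\[
\K_2(A_{k[u]})\to\K_2(A_S)\to\bigoplus_{P\notin\Sigma}\K_1(A_{k(P)})
\]
shows that $\beta$ is a sum of classes $\beta_\gamma$ with $P\notin\Sigma$ and of a class coming from $\K_2(A_{k[u]})=\K_2(A)$. The latter has the same value at $a$ and $b$.
\end{proof}

\section{An invariant of locally trivial classes}
\label{sec:invariant}

In this section and the next, $\cX$ is a split nodal model of genus $r$ with function field $F$. We first show that a class which is regular on $\cX$ and trivial at $\eta$ is trivial over every completion of $F$. Such a class can still be non-trivial on the local ring of $X$ at a node, and we then measure this by an element of $\Kbar(A)$.

We call $\xi\in\SK(A_F)$ \emph{regular} at a point $z\in\cX$ if it is the image of a class $\xi_z\in\K_1(A_{\cO_{\cX,z}})$. By Theorem~\ref{thm:gersten}, the class $\xi_z$ is unique, so these lifts are compatible with generization. We write $\xi(z)$ for the image of $\xi_z$ in $\K_1(A_{\kappa(z)})$.

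\begin{proposition}\label{prop:local}
Let $\xi\in\SK(A_F)$ be regular at all closed points of $\cX$, and assume that $\xi(\eta)=0$. Then $\xi\in\Sha(F,A_F)$.
\end{proposition}

\begin{proof}
The class $\xi$ is regular everywhere. We claim that $\xi(z)=0$ for every point $z$ other than the generic point of $\cX$. For $z=\eta$ this is the hypothesis.

A closed point $P$ of $\cX$ lies on $X$. Choose a point $\widetilde{P}\in\mathbb{P}^1_k$ above it; the two points have the same residue field. The image of $\xi_P$ over $\cO_{\mathbb{P}^1,\widetilde{P}}$ dies over $k(u)$. It is therefore zero by Theorem~\ref{thm:gersten}, and $\xi(P)=0$.

If $z$ is a closed point of the generic fiber, then $\kappa(z)$ is a finite extension of $k((q))$. Let $R$ be its ring of integers. By properness, $z$ extends to a morphism $\Spec R\to\cX$, which gives a local homomorphism $\cO_{\cX,P}\to R$ for some closed point $P$. Since $\xi(P)=0$, Lemma~\ref{lem:hensel} yields $\xi(z)=0$. This proves the claim.

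Now let $v\in\Omega_F$. The group $1+qk[[q]]$ is divisible, so $v$ vanishes on it. If some $a\in k[[q]]$ had $v(a)<0$, we would get $v(1+qa^N)<0$ for large $N$. Hence $k[[q]]\subseteq\cO_v$. By properness, $v$ has a center $z$ on $\cX$, and $z$ is not the generic point. Applying Lemma~\ref{lem:hensel} to the image of $\xi_z$ over the completion $\widehat{\cO}_v$ shows that $\xi$ dies over $F_v$.
\end{proof}

\begin{remark}
By Lemma~\ref{lem:hensel}, a class as in Proposition~\ref{prop:local} also dies over the fraction field of $\widehat{\cO}_{\cX,z}$ for every $z\in X$. Our counterexamples will therefore also apply to this family of overfields, which is the one used in patching.
\end{remark}

\begin{construction}\label{cons:rho}
Fix a node $P_i$. Let $R_i=\cO_{X,P_i}$, and let $S_i$ be the semilocal ring of $\mathbb{A}^1_k$ at $\{a_i,b_i\}$, so that
\[
R_i=\{f\in S_i\mid f(a_i)=f(b_i)\}.
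\]
Suppose that $g\in{\rm GL}(A_{R_i})$ becomes elementary over $S_i$, and choose a lift $\widetilde{g}\in{\rm St}(A_{S_i})$. Since $g(a_i)=g(b_i)$, the element $\widetilde{g}(a_i)^{-1}\widetilde{g}(b_i)$ lies in $\K_2(A)$. Two lifts differ by an element of $\K_2(A_{S_i})$, so by Lemma~\ref{lem:line}(2) the class
\[
\delta_i(g):=\big[\widetilde{g}(a_i)^{-1}\widetilde{g}(b_i)\big]\in\Kbar(A)
\]
depends only on $g$. As $\K_2(A)$ is central in ${\rm St}(A)$, the map $\delta_i$ is a homomorphism. It vanishes on ${\rm E}(A_{R_i})$, because for such $g$ the lift can be chosen in the image of ${\rm St}(A_{R_i})$. In view of Lemma~\ref{lem:line}(1), we obtain a homomorphism
\[
\delta_i\colon\ker\big(\K_1(A_{R_i})\to\K_1(A_{k(u)})\big)\to\Kbar(A).
\]

Now let $\xi\in\Sha(F,A_F)$. By Lemma~\ref{lem:purity}, $\xi$ is regular at $P_i$, and hence at $\eta$. It dies over the fraction field of $\widehat{\cO}_{\cX,\eta}$, so Theorem~\ref{thm:gersten} for this complete ring gives $\xi(\eta)=0$. Thus the restriction $\overline{\xi}_i\in\K_1(A_{R_i})$ of $\xi_{P_i}$ lies in the domain of $\delta_i$. We define the homomorphism
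\[
\rho\colon\Sha(F,A_F)\to\Kbar(A)^r,\qquad \rho(\xi)=\big(\delta_1(\overline{\xi}_1),\dots,\delta_r(\overline{\xi}_r)\big).
\]
\end{construction}

\section{Deforming nodal curves in ${\rm SL}_m(A)$}
\label{sec:lifting}

It is easy to write down matrices on the special fiber with prescribed invariants $\delta_i$. The difficulty is to lift them to $\cX$ while keeping the reduced norm equal to one. We show that this becomes possible after multiplication by a sufficiently general product of elementary matrices.

Let $G={\rm SL}_m(A)$ with $m\geq 3$, viewed as an algebraic group over $k$, and let
\[
R_0=\{f\in k[u]\mid f(a_i)=f(b_i)\text{ for all }i\}
\]
be the coordinate ring of $X\setminus\{\infty\}$.

\begin{proposition}\label{prop:lifting}
For every $g\in G(R_0)$, there are an element $h\in{\rm E}_m(A_{R_0})$, an open subset $U\subseteq\cX$ containing $X\setminus\{\infty\}$, and a morphism $U\to G$ whose restriction to $X\setminus\{\infty\}$ is $gh$.
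\end{proposition}

\begin{proof}
Choose a smooth projective compactification $\overline{G}$ of $G$. Regard $A$ as an affine space over $k$. The elementary subgroups $e_{ij}\colon A\to G$ generate $G$ over the algebraic closure, so some finite product of them is a dominant morphism $w\colon A^N\to G$.

Choose distinct rational points $c_0,\dots,c_r\in\mathbb{A}^1_k$, different from all $a_i$ and $b_i$. Choose also a finite-dimensional subspace $V\subseteq R_0$ which surjects onto $k^{r+1}$ under evaluation at these points. Let $T$ be the affine space $(A\otimes_kV)^N$, and consider
\[
\psi\colon(X\setminus\{\infty\})\times T\to G,\qquad \psi(u,t)=g(u)\,w(t(u)).
\]
The scheme $X\times T$ is smooth along $\{\infty\}\times T$. As a rational map to $\overline{G}$, $\psi$ is therefore defined at the generic point of this divisor, and it extends to a morphism $X\times T'\to\overline{G}$ for a dense open $T'\subseteq T$. The evaluation map
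\[
T\to G^{r+1},\qquad t\mapsto(\psi(c_0,t),\dots,\psi(c_r,t)),
\]
is dominant by the choice of $V$ and $w$. Since $k$ has characteristic zero, it is smooth at some $t\in T'(k)$. Put $h=w(t)\in{\rm E}_m(A_{R_0})$. Then $\varphi=\psi(-,t)\colon X\to\overline{G}$ extends $gh$.

Let $\cE$ be the pullback of the tangent bundle of $\overline{G}$ along $\varphi$. We claim that ${\rm H}^1(X,\cE)=0$. Put $D=c_0+\dots+c_r$. The differential of the evaluation map at $t$ factors through ${\rm H}^0(X,\cE)$, so ${\rm H}^0(X,\cE)\to\cE|_D$ is surjective. Hence ${\rm H}^1(X,\cE(-D))\to{\rm H}^1(X,\cE)$ is bijective. By Serre duality, the inclusion
\[
W:={\rm H}^0(X,\cE^\vee\otimes\omega_X)\subseteq{\rm H}^0(X,\cE^\vee\otimes\omega_X(D))
\]
is an equality. Since $X$ has arithmetic genus $r$, the Riemann--Roch theorem provides a non-constant $f\in{\rm H}^0(X,\cO_X(D))$, and we get $fW\subseteq W$. But $W$ is a finite-dimensional $k$-subspace of a $k(u)$-vector space, and $f$ is transcendental over $k$. So $W=0$, which proves the claim.

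The obstructions to extending $\varphi$ over the successive thickenings $\cX\otimes_{k[[q]]}k[q]/(q^j)$ lie in ${\rm H}^1(X,\cE)$. Thus $\varphi$ extends to a formal morphism. By Grothendieck's existence theorem, this comes from a morphism $\cX\to\overline{G}$, and we take for $U$ the preimage of $G$.
\end{proof}

\begin{theorem}\label{thm:surjective}
The homomorphism $\rho\colon\Sha(F,A_F)\to\Kbar(A)^r$ is surjective.
\end{theorem}

\begin{proof}
Let $\alpha_1,\dots,\alpha_r\in\K_2(A)$. Write $\alpha_i$ as a word in the generators of ${\rm St}(A)$, and multiply the parameter of each letter by a polynomial which is $1$ at $b_i$ and $0$ at the other $2r-1$ marked points. The product of these words is an element $\widetilde{g}\in{\rm St}(A_{k[u]})$ with
\[
\widetilde{g}(a_i)=1,\qquad\widetilde{g}(b_i)=\alpha_i\qquad\text{for all }i.
\]
For large $m$, its image $g$ lies in ${\rm E}_m(A_{k[u]})$. It satisfies $g(a_i)=g(b_i)=1$, so $g\in G(R_0)$.

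Apply Proposition~\ref{prop:lifting}, and let $\xi\in\SK(A_F)$ be the class of the resulting point of $G(F)$. It is regular at the closed points other than $\infty$ because these lie in $U$, and it is regular at $\infty$ by Lemma~\ref{lem:purity}. Moreover $\xi(\eta)=[gh]=0$, as $g$ and $h$ are elementary over $k[u]$. By Proposition~\ref{prop:local}, $\xi\in\Sha(F,A_F)$. Finally, $h$ is elementary over $R_i$, so $\overline{\xi}_i=[g]$, and $\delta_i(\overline{\xi}_i)$ is the class of $\alpha_i$.
\end{proof}

\section{$\K_2$ of twisted Laurent series}
\label{sec:laurent}

We now construct an algebra $A$ together with a surjection $\Kbar(A)\to\Z/n'$. The algebra has value group $\Z^3$. A symbol from a commutative field involves only two elements, whose values lie in a plane. We will show that transfers are accordingly induced from subgroups of rank two, and that some classes in $\K_2(A)$ are not.

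Let $n\geq3$ be a power of a prime $p$, and put $n'=n/\gcd(2,n)$. Let $k_0=\Q_p(\mu_n)$. The group $k_0^\times/k_0^{\times n}$ is a free $\Z/n$-module of rank $[k_0:\Q_p]+2$, so there is a Galois extension $L/k_0$ with group $\Gamma\cong(\Z/n)^3$. We fix a surjection from $\Lambda=\Z^3$ onto $\Gamma$, and let $\Lambda$ act on $L$ through it. We denote the standard basis of $\Lambda$ by $\sigma_1,\sigma_2,\sigma_3$ and the span of $\sigma_1,\sigma_2$ by $\Lambda_0$. The last coordinate of $\gamma\in\Q^3$ is written $\gamma_3$. Let
\[
Q=L^\times/\langle\lambda(\ell)/\ell\mid\lambda\in\Lambda_0,\ \ell\in L^\times\rangle
\]
be the group of $\Lambda_0$-coinvariants, and let $Q^{\sigma_3}$ be the subgroup fixed by $\sigma_3$.

\subsection{A homomorphism from local class field theory}
We begin with the arithmetic part of the argument.

\begin{lemma}\label{lem:theta}
There is a surjection $\theta\colon{\rm H}_1(\Lambda,L^\times)\to\Z/n'$ which vanishes on the image of ${\rm H}_1(\Lambda',L^\times)$ for every subgroup $\Lambda'\subseteq\Lambda$ of rank at most $2$.
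\end{lemma}

\begin{proof}
Let $\chi_1,\chi_2,\chi_3\in{\rm H}^1(\Gamma,\Z/n)$ be the basis dual to $\sigma_1,\sigma_2,\sigma_3$, and put $\omega=\chi_1\cup\chi_2\cup\chi_3$. This class takes the value $\pm1$ on the image of the fundamental class of $\Lambda$. Pairing with $2\omega$ is therefore a surjection
\[
{\rm H}_3(\Gamma,\Z)\to2(\Z/n)\cong\Z/n'.
\]
If $\Gamma'\subseteq\Gamma$ is generated by two elements, so is ${\rm H}^1(\Gamma',\Z/n)$. The restriction of $\omega$ is then a combination of cup products with a repeated factor of degree one, and $2\omega|_{\Gamma'}=0$ by graded commutativity.

By Tate's theorem in local class field theory \cite[Chapters IX, XI and XIII]{serre}, cup product with the fundamental class gives isomorphisms
\[
{\rm H}_3(\Gamma',\Z)=\widehat{\rm H}{}^{-4}(\Gamma',\Z)\xrightarrow{\cong}\widehat{\rm H}{}^{-2}(\Gamma',L^\times)={\rm H}_1(\Gamma',L^\times)
\]
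for all subgroups $\Gamma'\subseteq\Gamma$, compatible with corestriction. Finally, ${\rm H}_1(\Lambda,L^\times)\to{\rm H}_1(\Gamma,L^\times)$ is surjective by the five-term exact sequence. We let $\theta$ be the composite ${\rm H}_1(\Lambda,L^\times)\to{\rm H}_1(\Gamma,L^\times)\cong{\rm H}_3(\Gamma,\Z)\to\Z/n'$.
\end{proof}

\begin{lemma}\label{lem:thetabar}
There is a surjection $\overline{\theta}\colon Q^{\sigma_3}\to\Z/n'$ with the following property. Let $\lambda\in\Lambda_0$, let $\mu\in\Lambda$ with $s=\mu_3>0$, and let $d,d'\in L^\times$ satisfy $\mu(d)/d=\lambda(d')/d'$. Then the class of $\prod_{j=0}^{s-1}\sigma_3^j(d)$ lies in $Q^{\sigma_3}$ and is killed by $\overline{\theta}$.
\end{lemma}

\begin{proof}
In this proof we write $L^\times$ additively, as a module over $\Z[\Lambda]$. Let $I$ be the augmentation ideal, so that
\[
{\rm H}_1(\Lambda,L^\times)=\ker\big(I\otimes_{\Z[\Lambda]}L^\times\to L^\times\big).
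\]
Projecting to $\Z[\Lambda/\Lambda_0]=\Z[\sigma_3^{\pm1}]$ and dividing by $\sigma_3-1$ defines a $\Z[\Lambda]$-linear map $I\to\Z[\Lambda/\Lambda_0]$. This induces $\tau\colon{\rm H}_1(\Lambda,L^\times)\to Q$, which sends a cycle $\sum_i(\sigma_i-1)\otimes y_i$ to the class of $y_3$. The cycle condition $\sum_i(\sigma_i-1)y_i=0$ shows that the image of $\tau$ is exactly $Q^{\sigma_3}$.

If the class of $y_3$ in $Q$ is trivial, say $y_3=\sum_{i\leq2}(\sigma_i-1)y_i'$, then
\[
(\sigma_3-1)\otimes y_3=\sum_{i\leq2}(\sigma_i-1)\otimes(\sigma_3-1)y_i',
\]
and the cycle comes from ${\rm H}_1(\Lambda_0,L^\times)$. By Lemma~\ref{lem:theta}, $\theta$ vanishes on $\ker\tau$, so $\theta=\overline{\theta}\circ\tau$ for a surjection $\overline{\theta}$.

For $\lambda,\mu,d,d'$ as in the statement, $(\mu-1)\otimes d-(\lambda-1)\otimes d'$ is a cycle coming from the subgroup generated by $\lambda$ and $\mu$. It is killed by $\theta$, and its image under $\tau$ is $(1+\sigma_3+\dots+\sigma_3^{s-1})d$.
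\end{proof}

\subsection{The algebra and its residue map}
Consider the rings of twisted Laurent and power series
\[
B=L((z_1))((z_2)),\qquad\cO=B[[z_3]],\qquad A=B((z_3)),
\]
where $z_iz_j=z_jz_i$ and $z_i\ell=\sigma_i(\ell)z_i$ for $\ell\in L$. Then $A$ is a division algebra of degree $n^3$ over its center
\[
k=k_0((z_1^n))((z_2^n))((z_3^n)).
\]
Order $\Q^3$ lexicographically, with the last coordinate the most significant. The exponent of the leading term is a valuation $v\colon A^\times\to\Lambda$. Its associated graded ring is the twisted group ring $L[\Lambda]=\bigoplus_{\nu\in\Lambda}Lz^\nu$, which we also regard as a subring of $A$. Its last coordinate $v_3$ is a discrete valuation with ring $\cO$ and residue division ring $B$. The leading coefficient is a homomorphism $B^\times\to Q$. It induces
\[
\varepsilon\colon\K_1(B)=B^\times/[B^\times,B^\times]\to Q,
\]
which is equivariant for $\sigma_3$, acting on $B$ as conjugation by $z_3$.

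\begin{construction}\label{cons:phi}
Localization and d\'evissage give an exact sequence
\[
\K_2(A)\xrightarrow{\partial}\K_1(B)\xrightarrow{\iota}\K_1(\cO).
\]
For $b\in B^\times\subseteq\cO^\times$, the resolution $0\to\cO\xrightarrow{\cdot z_3}\cO\to B\to0$ shows that $\iota[b]=[b]-[\sigma_3(b)]$. Reducing modulo $z_3$, we see that the image of $\partial$ is fixed by $\sigma_3$. We can therefore define
\[
\Phi=\overline{\theta}\circ\varepsilon\circ\partial\colon\K_2(A)\to\Z/n'.
\]
This map is surjective. Indeed, if $y\in L^\times$ represents an element of $Q^{\sigma_3}$, then $\sigma_3(y)/y$ is a product of commutators $[z_i,\ell]$ with $i\leq2$ and $\ell\in L^\times$. These are commutators of units of $\cO$, so $\iota[y]=0$ and $[y]$ lies in the image of $\partial$.
\end{construction}

\subsection{Transfers from commutative fields}
It remains to show that $\Phi$ kills $\K_2(A)_{\rm dec}$. By a \emph{norm} on a finite-dimensional vector space $M$ over $A$ or $B$, we mean a function $w\colon M\to\Q^3\cup\{\infty\}$, finite on $M\setminus\{0\}$, for which there is a basis $(e_i)$ with
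\[
w\Big(\sum_ia_ie_i\Big)=\min_i\big(v(a_i)+w(e_i)\big).
\]
Such a basis is called \emph{orthogonal}. The restriction of a norm to a subspace is a norm \cite[Section 3.1]{tignol:wadsworth}. The associated graded group
\[
\gr M=\bigoplus_{\gamma\in\Q^3}\{w\geq\gamma\}/\{w>\gamma\}
\]
is a free module over $L[\Lambda]$, respectively $L[\Lambda_0]$, on the images of an orthogonal basis. A linear automorphism $c$ of $M$ is a \emph{similitude} of degree $\gamma$ if $w(cx)=w(x)+\gamma$ for all $x$. It induces a homogeneous automorphism $\widetilde{c}$ of $\gr M$.

Below, $\det$ denotes the Dieudonn\'e determinant, with values in $\K_1(B)$. For an automorphism of a free $L[\Lambda_0]$-module of finite rank, it is taken after extension of scalars along $L[\Lambda_0]\subseteq B$.

\begin{lemma}\label{lem:det}
If $c$ is a similitude of a normed $B$-vector space, then $\varepsilon(\det c)=\varepsilon(\det\widetilde{c})$.
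\end{lemma}

\begin{proof}
Fix an orthogonal basis $(e_i)$. The matrix of $\widetilde{c}$, read as a matrix over $B$, defines a similitude $c'$ of the same degree as $c$ which also induces $\widetilde{c}$. Hence $c'^{-1}c$ has a matrix $1+(u_{ij})$ with $v(u_{ij})>w(e_i)-w(e_j)$. Gaussian elimination with pivot $1+u_{11}$ replaces $u_{ij}$ by $u_{ij}-u_{i1}(1+u_{11})^{-1}u_{1j}$ for $i,j>1$, and this preserves the inequalities. By induction, $\det(c'^{-1}c)$ is represented by a product of elements with leading term $1$.
\end{proof}

The field $k$ is henselian for $v$, with residue field of characteristic zero. If $k'/k$ is a finite extension, then $v$ extends uniquely to a valuation $v\colon k'^\times\to\Q^3$. The extension is defectless, so $k'$ has an orthogonal basis over $k$.

\begin{lemma}\label{lem:norm}
Let $k'/k$ be finite and let $M$ be a finitely generated $A_{k'}$-module. Then $M$ has a norm over $A$ for which every $c\in k'^\times$ is a similitude of degree $v(c)$.
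\end{lemma}

\begin{proof}
The ring $A_{k'}$ is semisimple, so $M$ is a submodule of a free module of finite rank, and it suffices to treat $M=A\otimes_kk'$. Choose an orthogonal $k$-basis $(f_j)$ of $k'$ and put
\[
w\Big(\sum_ja_j\otimes f_j\Big)=\min_j\big(v(a_j)+v(f_j)\big).
\]
If $f_jc=\sum_lc_{jl}f_l$ with $c_{jl}\in k$, then $v(c_{jl})+v(f_l)\geq v(f_j)+v(c)$. It follows that $w(cx)\geq w(x)+v(c)$ for all $x$. The same inequality for $c^{-1}$ gives equality.
\end{proof}

\begin{proposition}\label{prop:transfers}
For every finite extension $k'/k$ and every finitely generated $A_{k'}$-module $M$, the composite $\Phi\circ M_*\colon\K_2(k')\to\Z/n'$ is zero.
\end{proposition}

\begin{proof}
Choose a norm $w$ on $M$ as in Lemma~\ref{lem:norm}, and let $\beta\in\K_2(k')$.

We first express $\varepsilon(\partial M_*\beta)$ in terms of $\gr M$. Let $\cO'\subseteq k'$ be the ring of the discrete valuation $v_3$, let $\pi$ be a uniformizer, and put $e=v_3(\pi)>0$. The subgroup $M^0=\{w_3\geq0\}$ is a finitely generated $\cO$-module and a flat $\cO'$-module. So $M^0\otimes_{\cO'}-$ is an exact functor from finitely generated $\cO'$-modules to finitely generated $\cO$-modules. It preserves torsion modules and induces $M\otimes_{k'}-$ on the quotient categories. The boundary of $\beta$ in $\K_1(\cO'/\pi)$ is the class of some $c\in\cO'^\times$. By naturality, $\partial M_*\beta$ is the class of the automorphism $c$ of $M^0/\pi M^0$.

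This module has a finite $c$-stable filtration whose quotients are the $B$-vector spaces
\[
M_j=\{w_3\geq j\}/\{w_3>j\},\qquad j\in\Q,\quad 0\leq j<e.
\]
If $(e_i)$ is an orthogonal basis of $M$, the vectors $z_3^{m}e_i$ with $m+w_3(e_i)=j$ give an orthogonal basis of $M_j$. The module $\gr M_j$ is the part of $\gr M$ in degrees with last coordinate $j$. Now put
\[
W=\gr M/(\widetilde{\pi}-1)\gr M.
\]
Since $\widetilde{\pi}$ is bijective and raises the last coordinate of the degree by $e$, the natural map $\bigoplus_{0\leq j<e}\gr M_j\to W$ is an isomorphism of $L[\Lambda_0]$-modules. It commutes with $\widetilde{c}$, so Lemma~\ref{lem:det} gives
\begin{equation}\label{eq:residue}
\varepsilon(\partial M_*\beta)=\varepsilon\big(\det(\widetilde{c}\mid W)\big).
\end{equation}

Next we show that $W$ is induced from a subgroup of rank two. Choose a plane $\Pi\subseteq\Q^3$ through the origin containing $v(\pi)$ and $v(c)$, and let $\Lambda'=\Pi\cap\Lambda$. As $v_3(\pi)\neq0$, we can write $\Lambda'=\Z\lambda\oplus\Z\mu$, where $\lambda>0$ generates $\Lambda'\cap\Lambda_0$ and $s=\mu_3>0$. The group $\Lambda/\Lambda'$ acts freely on $\Q^3/\Pi$. Choose representatives for its orbits, and let $M'\subseteq\gr M$ be the sum of the homogeneous components whose degree maps to one of these representatives. Then $M'$ is stable under $L[\Lambda']$, $\widetilde{\pi}^{\pm1}$ and $\widetilde{c}^{\pm1}$, and
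\[
\gr M=\bigoplus_{\nu\in\Lambda/\Lambda'}z^\nu M'.
\]
Put $W'=M'/(\widetilde{\pi}-1)M'$. The subgroup $\Lambda_0+\Lambda'$ consists of the $\nu\in\Lambda$ with $s\mid\nu_3$, so we obtain a $\widetilde{c}$-equivariant decomposition of $L[\Lambda_0]$-modules
\begin{equation}\label{eq:induced}
W=\bigoplus_{j=0}^{s-1}z_3^j\cdot\big(L[\Lambda_0]\otimes_{L[\Z\lambda]}W'\big).
\end{equation}
The $L[\Z\lambda]$-module $W'$ is isomorphic to the part of $M'$ in degrees with last coordinate in $[0,e)$. This is a graded module over a graded division ring, hence free. Its rank is finite by \eqref{eq:induced}.

Let $C$ be the matrix of $\widetilde{c}$ in a basis of $W'$. Let $d\in L^\times$ be the leading coefficient of a representative of the Dieudonn\'e determinant of $C$ over the division ring $L((z^\lambda))\subseteq B$. It is well defined up to elements $\lambda(\ell)/\ell$. On the $j$-th summand of \eqref{eq:induced}, the matrix of $\widetilde{c}$ is $\sigma_3^j(C)$. Thus \eqref{eq:residue} becomes
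\[
\varepsilon(\partial M_*\beta)=\prod_{j=0}^{s-1}\sigma_3^j(d)\quad\text{in }Q.
\]

Finally, multiplication by $z^\mu$ is a bijection of $W'$ which commutes with $\widetilde{c}$. It is semilinear for the automorphism of $L[\Z\lambda]$ which acts by $\mu$ on $L$ and fixes $z^\lambda$. Hence $C$ and $\mu(C)$ are conjugate over $L[\Z\lambda]$. Comparing determinants gives $\mu(d)/d=\lambda(d')/d'$ for some $d'\in L^\times$. Lemma~\ref{lem:thetabar} now shows that $\Phi(M_*\beta)=0$.
\end{proof}

\begin{corollary}\label{cor:k2bar}
For the division algebra $A$ of this section, $\Phi$ induces a surjection $\Kbar(A)\to\Z/n'$.
\end{corollary}

\section{Applications}
\label{sec:applications}

We now combine the previous two sections to answer Question~\ref{q:main}. We then read Theorem~\ref{thm:surjective} in the opposite direction, for algebras which do satisfy the local-global principle.

\subsection{Failure of the local-global principle}
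It remains only to write down split nodal models.

\begin{theorem}\label{thm:main-body}
Let $k$ and $A$ be as in Section~\ref{sec:laurent}, let $r\geq1$, and let $F$ be the function field of the curve \eqref{eq:curve} over $k((q))$. Then $A_F$ is a division algebra of degree $n^3$, and $\Sha(F,A_F)$ surjects onto $(\Z/n')^r$.
\end{theorem}

\begin{proof}
Let $\cX$ be the double cover of $\mathbb{P}^1_{k[[q]]}$ obtained by gluing the chart \eqref{eq:curve} to the chart
\[
y'^2=x'\prod_{i=1}^r(1-i^2x')^2+q\,x'^{\,2r+2}
\]
along $x'=1/x$, $y'=y/x^{r+1}$. It is flat and projective over $k[[q]]$, and it is smooth over $k[[q]]$ along $x'=0$. It is regular at the other closed points, since \eqref{eq:curve} expresses $q$ as a polynomial in $x$ and $y$. The special fiber is parametrized by $x=u^2$, $y=u\prod_i(u^2-i^2)$, and its only singularities are the $r$ nodes at which $u=i$ and $u=-i$ are glued. So $\cX$ is a split nodal model of genus $r$, and the surjection is given by Theorem~\ref{thm:surjective} and Corollary~\ref{cor:k2bar}. The index of $A$ does not change over $k((q))$, nor over the function field of a curve with a smooth rational point. Hence $A_F$ is a division algebra.
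\end{proof}

\begin{example}
Take $n=3$ and $r=1$. Then $k=\Q_3(\mu_3)((x_1))((x_2))((x_3))$, the algebra $A$ is a tensor product of three cyclic algebras of degree $3$, and $F$ is the function field of the elliptic curve $y^2=x(x-1)^2+q$ over $k((q))$. There is an element of $A_F^\times$ which is a product of commutators in $A_{F_v}^\times$ for every $v\in\Omega_F$, but not in $A_F^\times$.
\end{example}

\begin{corollary}\label{cor:kt-body}
For $F$ and $A$ as in Theorem~\ref{thm:main-body}, the groups $G={\rm SL}_2(A_F)$ and $H={\rm SL}_1(A_F)$ have the properties stated in Corollary~\ref{cor:kt}.
\end{corollary}

\begin{proof}
The group $H$ is anisotropic because $A_F$ is a division algebra. By theorems of Dieudonn\'e and Voskresenski\u{\i}, cf. \cite{gille:bourbaki}, the groups $G(E)/G(E)^+$ and $H(E)/R$ are both isomorphic to $\SK(A_E)$, naturally in the field extension $E/F$. So both kernels are isomorphic to $\Sha(F,A_F)\neq0$.
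\end{proof}

\subsection{Algebras of small degree}
For comparison, we record the positive result mentioned in Remark~\ref{rem:survey}.

\begin{proposition}\label{prop:biquaternion}
Let $F$ be the function field of a curve over a complete discretely valued field of residue characteristic zero, and let $D$ be a biquaternion $F$-algebra. Then $\Sha(F,D)=0$.
\end{proposition}

\begin{proof}
By Rost's theorem \cite{merkurjev}, there is an injection $\SK(D_E)\to{\rm H}^4(E,\Z/2)$, natural in the field extension $E/F$. By \cite{hhk:cohomology}, the map ${\rm H}^4(F,\Z/2)\to\prod_{v\in\Omega_F}{\rm H}^4(F_v,\Z/2)$ is injective.
\end{proof}

Through Theorem~\ref{thm:surjective}, this has a consequence in which semi-global fields no longer appear.

\begin{corollary}
If $A$ is a biquaternion algebra over a field $k$ of characteristic zero, then $\K_2(A)=\K_2(A)_{\rm dec}$.
\end{corollary}

\begin{proof}
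For a split nodal model of genus one over $k[[q]]$, the trivial group $\Sha(F,A_F)$ surjects onto $\Kbar(A)$.
\end{proof}

Question~\ref{q:main} is not settled here in degrees $8$ and $p^2$ with $p$ odd, nor for algebras of degree and exponent $4$. By Theorem~\ref{thm:surjective}, a negative answer in any of these cases would follow from a single algebra $A$ of that kind, over some field of characteristic zero, with $\Kbar(A)\neq0$.

\end{document}
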